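# Positive topological entropy for the cubic NLS on spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic Schrödinger equation on $\mathbb S^d$, $d\ge3$, focusing or defocusing, has arbitrarily small compact invariant sets of smooth solutions with positive topological entropy. For the focusing equation on $\mathbb S^2$ we find such sets near a constant solution. There is no potential, forcing or damping. The solutions follow, for all times, orbits in a horseshoe of a finite-dimensional normal form.

## 1. Introduction

We study the equation
$$i\partial_tu+\Delta u=\sigma|u|^2u,\qquad (t,x)\in\mathbb R\times\mathbb S^d,\quad\sigma=\pm1,\tag{1.1}$$
on the round unit sphere with normalized measure. It is Hamiltonian, and it conserves the energy and the mass
$$\frac12\int|\nabla u|^2+\frac\sigma4\int|u|^4,\qquad\int|u|^2.$$
It is locally well posed in $H^s$ for $s>d/2$; see [BGT] for finer results. On the circle it is integrable [GK].

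On compact manifolds, two kinds of global solutions have been studied extensively: periodic or quasi-periodic ones [CW, Bou, BP, BB], and energy cascades [CKSTT, Ch]. We look for a third kind, namely solutions that stay in a compact set and are chaotic for all times.

Chaotic invariant sets are known for damped or dissipative equations [HM1, BC, WZ]. They also exist when the equation has a chaotic invariant subsystem of finite dimension. For Hamiltonian Schrödinger equations, Li [Li] describes the question as largely open.

The closest results start from the observation that resonant normal forms can exchange energy between modes [GT]. Giuliani, Guardia, Martin and Pasquali [GGMP] found horseshoes in the normal forms of wave, beam and Hartree equations. Baldi, Giuliani, Guardia and Haus [BGGH] did so for the Kirchhoff equation. In both papers the PDE follows the horseshoe only for a finite time. The obstruction, pointed out in [GGMP], is that the horseshoe has infinitely many elliptic normal directions. A chaotic motion has continuous time spectrum, so it can excite all of them. We know of no published construction of positive entropy for (1.1).

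**Main results and strategy of the paper.**

**Definition 1.1.** A compact set $\mathcal K\subset C^\infty(\mathbb S^d)$ is *invariant* if every solution starting in $\mathcal K$ is global and stays in $\mathcal K$. Let $n(T,\delta)$ be the largest number of orbits in $\mathcal K$ that are pairwise $\delta$-separated in $L^\infty([0,T];L^2)$. The *topological entropy* of $\mathcal K$ is
$$h_{\rm top}(\mathcal K)=\lim_{\delta\to0}\limsup_{T\to\infty}T^{-1}\log n(T,\delta).$$

**Theorem 1.2.** *Let $d\ge3$ and $\sigma=\pm1$. There is $c>0$, and for every $s$ there are $C_s,m_s>0$, with the following property. For every $0<m<m_s$, equation (1.1) has a compact invariant set $\mathcal K\subset C^\infty(\mathbb S^d)$ such that*
$$h_{\rm top}(\mathcal K)\ge cm,\qquad \frac m2\le\|u\|_{L^2}^2\le2m,\qquad\|u\|_{H^s}\le C_s\sqrt m\qquad(u\in\mathcal K).$$

**Theorem 1.3.** *Let $d=2$ and $\sigma=-1$. For every $s$, every $H^s$-neighbourhood of the circle of constants $\{\sqrt3e^{i\theta}\}$ contains a compact invariant set $\mathcal K\subset C^\infty(\mathbb S^2)$ with $h_{\rm top}(\mathcal K)>0$.*

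By the variational principle, (1.1) then has ergodic invariant measures of positive entropy carried by smooth functions. In particular, some precompact orbits are not almost periodic. We do not treat the defocusing equation on $\mathbb S^2$. We also do not claim that every orbit of the horseshoe persists.

In a suitable symmetry class, (1.1) consists of a slow finite-dimensional system coupled to fast oscillators, all of positive energy. The slow system has a horseshoe, which provides exponentially many approximate periodic solutions of the PDE. We then repeat three steps.

1. By the pigeonhole principle, many solutions of period $T$ agree near time $0$ to very high precision. Keeping only these costs $o(T)$ in the logarithm of their number.
2. We concatenate them in all possible orders. This gives approximate solutions of much longer period.
3. We correct these by a Newton method. Since the fast energy is positive, small eigenvalues move monotonically with a parameter, and one value of the parameter is good for half of the concatenations.

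The Newton method with separated singular sites follows [CW, Bou], and the use of eigenvalue monotonicity follows [BB]. Approximate inverses go back to [Z]. Hierarchical concatenation of words is classical in symbolic dynamics [Gr]. For almost invariant slow manifolds and periodic orbits near them, see [Bam, Mac, GL].

## 2. Functional setting and main Propositions

### 2.1 Functional setting

Set $\langle U,V\rangle=\operatorname{Re}\int U\bar V$ and $\Lambda_\ell=\ell(\ell+d-1)$. Gradients refer to this product, and a Hamiltonian $H$ generates $iU'=\nabla H(U)$.

**Definition 2.1.** A *slow–fast system* consists of the following data.

* A closed complex subspace $\mathfrak h=\bigoplus\mathfrak h_\ell$ of $L^2(\mathbb S^d)$, where $\mathfrak h_\ell$ consists of spherical harmonics of degree $\ell$.
* An operator $Q$, equal to $q_\ell$ on $\mathfrak h_\ell$. Here $q_\ell=0$ for $\ell\le\ell_0$, while $1\le q_\ell\le C\ell^2$ and $q_{\ell+1}-q_\ell\ge\ell/C$ for $\ell>\ell_0$.
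* Two Poisson commuting Hamiltonians $H_\beta=\frac\beta2\langle QU,U\rangle+\mathcal N_\beta(U)$ and $M_\beta$, depending on a large parameter $\beta$.

We require $\mathcal N_\beta$ and $M_\beta$ to be finite sums of terms $\kappa(\beta)\int J_1U\cdots J_pU$, with $p\le4$ and $p\le2$ respectively. Each $\kappa$ is a real polynomial in $\beta^{-1/2}$. Each $J$ has the form $JU=\sum(j_\ell\operatorname{Re}U_\ell+j'_\ell\operatorname{Im}U_\ell)$, with bounded real sequences $j_\ell,j'_\ell$.

We call $\ker Q$ the *core* and write $P$ for the projection on it. Let $h$ and $M_\infty$ be the restrictions to the core of the limits of $\mathcal N_\beta$ and $M_\beta$ as $\beta\to\infty$. The gradient $\nabla M_\beta$ is affine and preserves the core, so $h$ and $M_\infty$ commute.

**Definition 2.2.** The core is *chaotic*, with rate $h_0>0$, if it contains a compact set $K$, invariant under the flow of $h$, with the following properties.

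**(H1)** The vectors $\nabla h$ and $\nabla M_\infty$ are independent on $K$. Over $K$, the linearized flow has a uniform exponential dichotomy on
$$\{\nabla h,\nabla M_\infty\}^\perp/\operatorname{span}\{i\nabla h,i\nabla M_\infty\}.$$

**(H2)** There are $C,\delta_0>0$ such that, for every large $L$, some $T\in[L,CL]$ admits at least $e^{h_0T}$ curves $V:\mathbb R/T\mathbb Z\to K$ that are pairwise $\delta_0$-separated in the supremum norm. Each of them solves
$$-iaV'+\lambda\nabla M_\infty(V)+\nabla h(V)=0$$
for some constants with $|a-1|+|\lambda|\le C/T$.

### 2.2 Main Propositions

**Proposition 2.3.** *In each of the following cases there is a slow–fast system with chaotic core.*

*(i) For $d\ge3$, the set $K$ lies in the unit sphere of $\mathfrak h$. The formula $u=\beta^{-1/2}e^{-i\Lambda_{\ell_0}t}U(t/\beta)$ takes solutions of $H_\beta$ to solutions of (1.1).*

*(ii) For $d=2$ and $\sigma=-1$, solutions of $H_\beta$ give solutions of (1.1) through*
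$$u=\sqrt\rho\,e^{i\rho t}\big(1+\Xi_\beta U(t/\beta)\big),\qquad\rho=3+\beta^{-2}/2.$$
*Here $\Xi_\beta$ is a real-linear automorphism of $\mathfrak h$, of norm $O(\beta^{-2})$ in every $H^s$.*

*In both cases the flow of $M_\beta$ rotates the phase of $u$ at constant speed.*

The proof is in Section 3.

**Proposition 2.4.** *Consider a slow–fast system with chaotic core, and let $s>d/2$ and $\delta>0$. For every large $\beta_0$ there are real numbers $\beta,\lambda$, with $|\beta-\beta_0|\le1$, and a compact set $\mathcal K_0\subset C^\infty\cap\mathfrak h$ invariant under the flow of $H_\beta+\lambda M_\beta$. This set lies within distance $\delta$ of $K$ in $H^s$, and $h_{\rm top}(\mathcal K_0)\ge h_0-\delta$.*

The proof occupies Sections 4 and 5.

### 2.3 Proof of Theorems 1.2 and 1.3

We may assume $s>d/2$. Take $\delta=\min(h_0/2,1/10)$, and map $\mathcal K_0$ to the variable $u$ by Proposition 2.3. The image is invariant for (1.1) up to a phase factor common to all orbits. So the union $\mathcal K$ of its phase rotations is compact and invariant.

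A common phase factor does not change distances. Hence $h_{\rm top}(\mathcal K)\ge h_0/(2\beta)$. For Theorem 1.2 take $\beta_0=1/m$, and for Theorem 1.3 let $\beta_0\to\infty$. ∎

## 3. The slow systems

By a *horseshoe* we mean a compact hyperbolic invariant set without equilibria, on which the flow is a suspension of a transitive subshift of finite type with positive entropy.

### 3.1 The resonant system for $d\ge3$

Write points of $\mathbb S^d$ as $(z_1,z_2,y)\in\mathbb C^2\times\mathbb R^{d-3}$. Given $n\in\mathbb N$, let $\ell_0=10n$, and let $\mathfrak h$ consist of the functions such that
$$u(e^{i\theta}z_1,e^{i\theta}z_2,y)=e^{i\ell_0\theta}u,\qquad u(e^{i\pi/n}z_1,z_2,y)=-u,\qquad u(z_2,z_1,y)=u.$$
These conditions are preserved by $\Delta$ and by $u\mapsto|u|^2u$.

The first condition forces degree at least $\ell_0$, with equality only for holomorphic polynomials in $(z_1,z_2)$. Such maximally rotating sectors appear in [CEL]. We take
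$$Q=-\Delta-\Lambda_{\ell_0},\qquad\mathcal N_\beta=\frac\sigma4\int|U|^4,\qquad M_\beta=\frac12\int|U|^2.$$
This is a slow–fast system, related to (1.1) as in Proposition 2.3(i).

Let $f_j$ be the $L^2$-normalization of $z_1^{jn}z_2^{(10-j)n}$. The core consists of the functions
$$V=a_1f_5+a_2\frac{f_3+f_7}{\sqrt2}+a_3\frac{f_1+f_9}{\sqrt2}.$$

**Lemma 3.1.** *For $n$ large, the flow induced by $h$ on $\mathbb{CP}^2$ has, modulo the symmetry $a_2\mapsto-a_2$, a horseshoe in an energy level.*

*Proof.* Changing $\sigma$ reverses time, so take $\sigma=1$.

*The coefficients.* The integral of $|z_1|^{2p}|z_2|^{2q}$ equals $p!\,q!$ times a function of $p+q$. Hence $\int f_{j_1}f_{j_2}\bar f_{j_3}\bar f_{j_4}$ vanishes unless $j_1+j_2=j_3+j_4$. In that case it equals, up to a positive factor independent of the indices,
$$\binom{20n}{(j_1+j_2)n}^{-1}\prod_{r=1}^4\binom{10n}{j_rn}^{1/2}.$$
By Stirling's formula this is asymptotic to a positive constant times $n^{-1/2}e^{-10nE}$, where
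$$E=2S\Big(\frac{j_1+j_2}{20}\Big)-\frac12\sum_rS\Big(\frac{j_r}{10}\Big),\qquad S(x)=-x\log x-(1-x)\log(1-x).$$
By concavity, $E>0$ unless the four indices coincide.

Write $a_j=\sqrt{I_j}e^{i\theta_j}$. Terms with $\{j_1,j_2\}=\{j_3,j_4\}$ depend only on the actions. Up to conjugation and the reflection $j\mapsto10-j$, the other terms are:

| indices | monomial | $E$ |
|---|---|---|
| $3,7;5,5$ | $a_2^2\bar a_1^2$ | $0.082\ldots$ |
| $1,5;3,3$ | $a_3a_1\bar a_2^2$ | $0.101\ldots$ |
| $1,7;3,5$ | $a_3\bar a_1I_2$ | $0.22\ldots$ |
| $1,9;5,5$ | $a_3^2\bar a_1^2$ | $0.36\ldots$ |
| $1,9;3,7$ | $a_3^2\bar a_2^2$ | $0.45\ldots$ |

On $I_1+I_2+I_3=1$ we use the angles $\varphi_1=\theta_2-\theta_1$ and $\varphi_2=\theta_3+\theta_1-2\theta_2$. Their conjugate actions are $P_1=I_2+2I_3$ and $P_2=I_3$. Up to a constant factor,
$$h=h_{\rm int}(P_1,P_2)+\varepsilon_1I_1I_2\cos2\varphi_1+\varepsilon_2\big(I_2\sqrt{I_1I_3}\cos\varphi_2+o(1)\big).$$
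As $n\to\infty$ we have $\varepsilon_1\to0$ and $\nu:=\varepsilon_2/\varepsilon_1\to0$. The quadratic polynomial $h_{\rm int}$ tends to $\sum c_jI_j^2$, with all $c_j>0$. All terms are $\pi$-periodic in $\varphi_1$, and we take $\varphi_1$ modulo $\pi$.

*Rescaling.* The minimum $P^*$ of $h_{\rm int}$ converges to an interior point of the simplex. Put $(P_1,P_2)=P^*+\sqrt{\varepsilon_1}\,p$ and rescale time. The Hamiltonian becomes $H_0+\nu H_1$, where $H_0$ is independent of $\varphi_2$. In $C^\infty$ on compact sets,
$$H_0\to\tfrac12Ap\cdot p+g_0\cos2\varphi_1,\qquad H_1\to g_1\cos\varphi_2,$$
with $A$ positive definite and $g_0,g_1>0$. Since $I_1=1-P_1+P_2$ and $I_2=P_1-2P_2$,
$$\varkappa:=\frac{A_{12}}{A_{11}}=-\frac{c_1+2c_2}{c_1+c_2}\in(-2,-1).$$

In the limit system, $\varphi_1$ is a pendulum and $\dot\varphi_2=\omega+\varkappa\dot\varphi_1$, where $\omega=p_2\det A/A_{11}$. For $\omega\ne0$, the saddle of the pendulum gives a hyperbolic periodic orbit $\gamma$. It has a cylinder of homoclinic orbits, on which $\varphi_1$ increases from $0$ to $\pi$ and $\varphi_2=\vartheta+\omega t+\varkappa\varphi_1(t)$. For large $n$, $H_0$ has a nearby periodic orbit and homoclinic cylinder, because $p_2$ remains a first integral.

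*Splitting.* We use the Poincaré–Melnikov theorem [HM2, DG] in the following form. Let $\chi$ be a periodic function with $\omega\chi'=\partial_{\varphi_2}H_1|_\gamma$, and set
$$\mathfrak M(\vartheta)=\int_{\mathbb R}\big(\chi'(\varphi_2)\dot\varphi_2-\partial_{\varphi_2}H_1\big)\,dt$$
along the homoclinic orbits. Within the energy level, the perturbed stable and unstable manifolds are separated in the $p_2$ direction by $\nu\mathfrak M+O(\nu^2)$, in $C^1$. The remainder is locally uniform in $H_0$ and $H_1$.

As $n\to\infty$, $\mathfrak M$ converges in $C^1$ to
$$-\frac{g_1\varkappa}{\omega}\operatorname{Im}\Big(e^{i\vartheta}\int_{\mathbb R}\dot\varphi_1e^{i\omega t+i\varkappa\varphi_1(t)}dt\Big).$$
At $\omega=0$ the integral equals $(e^{i\pi\varkappa}-1)/(i\varkappa)\neq0$. Fix a small $\omega>0$ for which it is still nonzero. Then $\mathfrak M$ has simple zeros for large $n$, and there is a transverse homoclinic orbit. The Smale–Birkhoff theorem [KH] gives the horseshoe. ∎

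We fix such an $n$ from now on.

### 3.2 The two-sphere

Let $\mathfrak h$ consist of the functions on $\mathbb S^2$ that are even in each Cartesian coordinate. Put $\varepsilon=1/\beta$, $\rho=3+\varepsilon^2/2$ and $u=\sqrt\rho e^{i\rho t}(1+\xi)$, with $\xi=A+iB$. The equation for $\xi$ has Hamiltonian
$$\mathcal H=\frac12\sum_\ell\Big((\Lambda_\ell-2\rho)\|A_\ell\|^2+\Lambda_\ell\|B_\ell\|^2\Big)-\rho\int\Big(A|\xi|^2+\frac14|\xi|^4\Big).$$
For $U=X+iY$, define $\xi=\Xi_\beta U$ by
$$(A_0,B_0)=(\varepsilon^3X_0,\varepsilon^2Y_0),\qquad(A_2,B_2)=(\varepsilon^2X_2,\varepsilon^3Y_2),$$
$$(A_\ell,B_\ell)=\varepsilon^{5/2}(s_\ell X_\ell,s_\ell^{-1}Y_\ell),\qquad s_\ell^4=\frac{\Lambda_\ell}{\Lambda_\ell-6},\quad\ell\ge4.$$
This multiplies the symplectic form by $\varepsilon^5$. In the time $\tau=\varepsilon t$ we obtain a slow–fast system with $\ell_0=2$ and
$$H_\beta=\varepsilon^{-6}\mathcal H,\qquad M_\beta=\varepsilon^{-3}\Big(A_0+\frac12\int|\xi|^2\Big),\qquad q_\ell=\sqrt{\Lambda_\ell(\Lambda_\ell-6)}\quad(\ell>2).$$
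Since $\int A_2B_0^2=0$, the limits are
$$M_\infty=X_0,\qquad h=-3X_0^2+3\|Y_2\|^2-\frac12\|X_2\|^2-3\int X_2^3.$$

The real part of $\mathfrak h_2$ has the orthonormal basis $\frac{\sqrt5}2(3x_3^2-1)$, $\frac{\sqrt{15}}2(x_1^2-x_2^2)$. In the corresponding coordinates $(\alpha_1,\alpha_2)$,
$$\int X_2^3=\frac{2\sqrt5}7(\alpha_1^3-3\alpha_1\alpha_2^2).$$
After a rescaling, the flow of $h$ on $X_0=Y_0=0$ is therefore that of the Hénon–Heiles type Hamiltonian
$$\mathsf H=\tfrac12|p|^2-\tfrac12|q|^2+\tfrac13q_1^3-q_1q_2^2.$$

**Lemma 3.2.** *For small $E>0$, the level $\mathsf H=E$ contains a horseshoe.*

This is an instance of the shadowing results of [TS, BN]. We include a proof.

*Proof.* In the variables $x=(q-p)/\sqrt2$ and $y=(q+p)/\sqrt2$, the quadratic part of $\mathsf H$ is $-x\cdot y$. There are three homoclinic loops $q=\frac32\operatorname{sech}^2(t/2)\,v_j$, where the $v_j$ are unit vectors with $v_i\cdot v_j=-1/2$ for $i\neq j$. Their normal variational equation $\ddot\xi=(1+2|q|)\xi$ has no nonzero bounded solution. So each loop is transverse in the level $\mathsf H=0$.

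Belitskii's theorem [Be] states that a smooth vector field is $C^1$-linearizable at a hyperbolic equilibrium if its eigenvalues satisfy $\operatorname{Re}\mu_i\ne\operatorname{Re}\mu_j+\operatorname{Re}\mu_k$ whenever $\operatorname{Re}\mu_j<0<\operatorname{Re}\mu_k$. So, after a $C^1$ change of variables tangent to the identity, the local flow is $(e^{-t}x,e^ty)$. The function $\mathsf H$ is $C^1$ and vanishes on $x=0$ and on $y=0$. Its invariance makes $\partial_y\mathsf H(x,0)$ homogeneous of degree one, and hence equal to $-x$.

Fix a small $r>0$. Let $x$ and $y$ have length $r$ and lie near $rv_i$ and $rv_j$, with $i\ne j$. The equation $\mathsf H(x,\varsigma y)=E$ has a solution $\varsigma>0$, which tends to zero with $E$ in $C^1$ as a function of $(x,y)$. The corresponding orbit passes from $(x,\varsigma y)$ to $(\varsigma x,y)$.

Take any sequence of loops in which consecutive loops differ. Describe the $k$-th passage by the angles $\xi_k$ of $x$ and $\zeta_k$ of $y$, measured from the incoming and outgoing loops. On the entry section, use as coordinates the energy, the angle of $x$, and the component of $y$ normal to the loop. Consecutive passages lie on one orbit precisely when
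$$\xi_{k+1}=g(\zeta_k)+o(1),\qquad\tilde g(\zeta_k)=o(1).$$
Here $g$ and $\tilde g$ describe the Poincaré map along the loop, $g(0)=\tilde g(0)=0$, and $\tilde g'(0)\ne0$ by transversality. The remainders depend on $(\xi_k,\zeta_k,\xi_{k+1},\zeta_{k+1})$ and tend to zero in $C^1$ with $E$.

The contraction principle in $\ell^\infty$ gives a unique small solution, depending continuously on the sequence of loops. Differentiating the equations gives
$$|\delta\zeta_k|+|\delta\xi_{k+1}|\le o(1)\big(|\delta\xi_k|+|\delta\zeta_{k+1}|\big),$$
which is the cone condition for uniform hyperbolicity. ∎

### 3.3 Proof of Proposition 2.3

For $d\ge3$, let $K$ be the preimage of the horseshoe in the unit sphere of the core. For $d=2$, let $K$ be the horseshoe in $X_0=Y_0=0$. Hyperbolicity gives (H1).

For all large $j$ in an arithmetic progression, a horseshoe has exponentially many closed orbits of combinatorial length $j$. Their periods lie in $[j/C,Cj]$. For $d\ge3$ we double the periods in order to lift these orbits to $\mathbb{CP}^2$. Hence, for some $h_0>0$ and some $T$ comparable to $j$, at least $e^{h_0T}$ distinct closed orbits have a period $T'\in[T,T+1]$.

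Lift each of them to a solution $V$ in $K$. Then $V(T')=e^{i\theta}V(0)$ with $0\le\theta<2\pi$, and $\theta=0$ if $d=2$. The curve $e^{-i\theta\tau/T}V(\tau T'/T)$ is $T$-periodic and solves the equation in (H2), with $a=T/T'$ and $\lambda=a\theta/T$.

Finally, hyperbolic sets are expansive [Bow]: two orbits that stay sufficiently close under a reparametrization of time coincide. This gives the separation in (H2). ∎

## 4. The linearized operator

Fix a slow–fast system with chaotic core, and fix $s>d/2$. Constants $C$ may depend on these data, but not on $\beta_0$, the period, or the step of the iteration. Throughout, $|\beta-\beta_0|<\beta_0/2$.

We look for $T$-periodic functions $U$ and constants $c=(a,\lambda)$ for which
$$F(U,c):=-iaU'+\lambda\nabla M_\beta(U)+\nabla H_\beta(U)$$
is small. Set $\|U\|=\sup_\tau\|U(\tau)\|_{H^s}$, and call $\|F\|$ the *defect*. We write $\|\cdot\|_2$ for the norm of $L^2(d\tau;\mathfrak h)$.

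To allow complex $\beta$, we complexify the real space $\mathfrak h$. We extend the operator $i$ linearly and the product $\langle\cdot,\cdot\rangle$ bilinearly. All families below are holomorphic in $\beta$ and real for real $\beta$.

A *site* $(\omega,\ell)$, with $0\le\omega\in\frac{2\pi}T\mathbb Z$, is the space $\mathfrak h_\ell\cos\omega\tau+\mathfrak h_\ell\sin\omega\tau$. A function has *order* $R$ if it involves only sites with $\omega,\ell\le R$. We write $\Pi_R$ for the corresponding projection. Orders add under multiplication.

### 4.1 The neutral directions

Put
$$\mathcal L=-ia\partial_\tau+\lambda\nabla^2M_\beta(U)+\nabla^2H_\beta(U),\qquad Y_1=U',\qquad Y_2=i\nabla M_\beta(U).$$
Then $\partial_cF=-(iY_1,iY_2)$. Differentiating $\langle\nabla H_\beta,i\nabla M_\beta\rangle=0$ gives $\nabla^2H_\beta\,i\nabla M_\beta=\nabla^2M_\beta\,i\nabla H_\beta$. The following identities, pointwise in $\tau$, now follow by substitution:
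$$\mathcal LY_1=F',\qquad\mathcal LY_2=\nabla^2M_\beta\,iF,\qquad\mathcal L(\phi Y_j)=\phi\mathcal LY_j-a\phi'iY_j,\tag{4.1}$$
$$\langle\mathcal Lw,Y_j\rangle=a\langle w,iY_j\rangle'+\langle w,\mathcal LY_j\rangle,\tag{4.2}$$
$$\langle F,Y_1\rangle=(H_\beta+\lambda M_\beta)',\qquad\langle F,Y_2\rangle=-aM_\beta'=a\langle iY_2,Y_1\rangle.\tag{4.3}$$
Here $\phi$ is a scalar function of $\tau$.

We remove the two neutral directions by considering the symmetric operator
$$\mathcal Mw=\mathcal Lw+\sum_{j=1}^2\big(\langle w,Y_j\rangle iY_j+\langle w,iY_j\rangle Y_j\big).$$
Let $\Gamma$ be the Gram matrix $\langle Y_j,Y_k\rangle$. For a trajectory $V$ of $h$ in $K$, define $\mathcal M_V$ on the core in the same way, using $h$, $M_\infty$ and $c=(1,0)$.

**Lemma 4.1.** *For every compactly supported $w$ with values in the core, $\|w\|_2\le C\|\mathcal M_Vw\|_2$, uniformly in $V$.*

*Proof.* Here $F=0$, and $\Gamma$ is uniformly positive by (H1). Let $f=\mathcal M_Vw$ and $\zeta_j=\langle w,iY_j\rangle$. Pairing with $Y_j$ gives $\zeta'+\Gamma\zeta=\langle f,Y\rangle$. Hence $\|\zeta\|_{H^1}\le C\|f\|_2$.

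Subtracting $(\Gamma^{-1}\zeta)\cdot iY$ from $w$, we reduce to the case $\zeta=0$. The equation is then
$$w'+i\nabla^2h(V)w-\langle w,Y\rangle\cdot Y=if.$$
Write $w=w_0+\phi\cdot Y$ with $w_0\perp Y_1,Y_2$. Modulo $Y_1,Y_2$, this is the inhomogeneous linearized equation in the bundle of (H1). The dichotomy gives $\|w_0\|_2\le C\|f\|_2$.

Pairing once more with $Y_j$, and using $\langle w_0',Y_j\rangle=-\langle w_0,Y_j'\rangle$, gives $\phi'-\Gamma\phi=O(|w_0|+|f|)$. Multiplying by $\phi$ and integrating, we obtain $\|\phi\|_2\le C\|f\|_2$. ∎

### 4.2 Admissible families

Fix a length $L_0\ge1$, large compared with the constant in Lemma 4.1. All periods below are much larger than $L_0$.

**Definition 4.2.** A family $(U,c)$ on a disc of parameters is *$\eta$-admissible* if the following holds at each $\beta$.

* On every time interval of length $L_0$, there is a trajectory $V$ in $K$ such that $U-V$ and its first two time derivatives are at most $\eta$ in $H^s$.
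* $|a-1|+|\lambda|+\beta_0|\partial_\beta c|+\|\partial_\beta U\|+\|\partial_\beta U'\|\le\eta$.

From now on $\eta$ is sufficiently small and $\beta_0$ is sufficiently large. Write
$$a^{-1}\mathcal M=\mathcal D+\mathcal A,\qquad\mathcal D=-i\partial_\tau+\gamma Q,\qquad\gamma=\beta/a.$$
On the site $(\omega,\ell)$, the operator $\mathcal D$ is normal with eigenvalues $\pm\omega+\gamma q_\ell$. The operator $\mathcal A(\tau)$ and its time derivative are uniformly bounded on $\mathfrak h$. Fix a constant $\Theta$ larger than twice the norm of $\mathcal A$. Admissibility also gives
$$|\partial_\beta\gamma-1|+\|\partial_\beta\mathcal A\|_{\rm op}\le C(\eta+\beta_0^{-1}).\tag{4.4}$$

**Lemma 4.3.** *For large $R$, every periodic $w=\Pi_RPw$ satisfies $\|w\|_2\le C\|\Pi_RP(\mathcal D+\mathcal A)w\|_2$.*

*Proof.* On each interval of length $L_0$, the operator $P(\mathcal D+\mathcal A)P$ differs from some $\mathcal M_V$ by $O(\eta+\beta_0^{-1/2})$. Apply Lemma 4.1 to $\chi_jw$, where $\sum\chi_j^2=1$, the supports have length at most $L_0$, and $\sum|\chi_j'|^2\le CL_0^{-2}$. Summing gives $\|w\|_2\le C\|P(\mathcal D+\mathcal A)w\|_2$.

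Let $g=\Pi_RP(\mathcal D+\mathcal A)w$. Then $\|w'\|_2\le C(\|g\|_2+\|w\|_2)$, and so
$$\|(1-\Pi_R)P\mathcal Aw\|_2\le R^{-1}\|(P\mathcal Aw)'\|_2\le CR^{-1}(\|g\|_2+\|w\|_2).$$
The last term is absorbed for large $R$. ∎

### 4.3 Non-resonance conditions

Let $N'$ be large, and set
$$N=(N')^6,\qquad b=\lceil4N'\rceil,\qquad R_j=15^jb^5\quad(0\le j<30).$$
Assume that $T\le CN^{d+5}$, and that $(U,c)$ is admissible with $U$ of order $2N'$. Then $\mathcal A$ connects only sites whose coordinates differ by at most $b$. On functions of order $O(N)$, all the norms we use are equivalent up to factors $N^C$.

A *system of inverses* on a disc is a family of linear maps $G_j$, $0\le j<30$, from functions of order $R_j$ to functions of order $2R_j$, such that
$$\|G_jf\|_2\le N^{3d+11}\|f\|_2,\qquad\|\mathcal MG_jf-f\|_2\le2^{-b/2}\|f\|_2.$$

**Lemma 4.4.** *(i) If $N\le\beta_0^{1/2}$, there is a system of inverses on the whole disc of admissibility.*

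*(ii) Suppose that this disc has real centre $\beta'$ and radius $r=\frac12N^{-d-3}$. Then, for all real $\beta''$ with $|\beta''-\beta'|<r/2$ outside a set of measure at most $r/2$, there is a system of inverses on $|\beta-\beta''|<2N^{-6d-18}$.*

*Proof.* Fix $R=R_j$. Call a site *regular* if $|\pm\omega+\gamma q_\ell|\ge\Theta$ for both signs, throughout the disc.

*Step 1: choice of the truncation.* We find $\varpi\in[R+b^2,2R]$ such that all sites with
$$\varpi-b^2<\max(\omega,\ell)\le\varpi$$
are regular. In case (i), any $\varpi$ works.

In case (ii), the numbers $\gamma(\beta')q_\ell$ that exceed $R/2$ are at least $\sqrt R/C\gg b^2$ apart. Choose $[\varpi-b^2,\varpi]$ at distance at least $\Theta+1$ from all of them. For $\ell\le N$, the numbers $\gamma q_\ell$ vary by at most $CrN^2<1$ on the disc. So the sites with $\omega>\varpi-b^2$ are regular. The sites with $\ell>\varpi-b^2$ are regular because $|\gamma|q_\ell\ge3\varpi$.

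*Step 2: the truncated operator.* Let $\mathcal B=\Pi_\varpi(\mathcal D+\mathcal A)\Pi_\varpi$. In case (i), its core block has bounded inverse by Lemma 4.3. Its complementary diagonal block has inverse of norm $O(\beta_0^{-1})$, and the off-diagonal blocks are bounded. Hence $\mathcal B^{-1}$ is bounded.

In case (ii), for real $\beta$, $\mathcal B$ is an analytic family of symmetric matrices of size at most $CTN^{d+1}\le CN^{2d+6}$. Choose analytic branches $\mu(\beta)$ of eigenvalues, with unit eigenvectors $w$, and let $z=(1-P)w$. Lemma 4.3 gives
$$\|Pw\|_2\le C(|\mu|+\|z\|_2).$$
So there is a constant $\mu_0>0$ such that $|\mu|\le\mu_0$ implies $\|z\|_2\ge\mu_0$. At such points, (4.4) yields
$$\partial_\beta\mu=\partial_\beta\gamma\,(Qz,z)_2+(\partial_\beta\mathcal A\,w,w)_2\ge\mu_0^2/4.$$
Each branch therefore crosses $[-\mu_0,\mu_0]$ at most once, with slope bounded below.

It follows that $\|\mathcal B^{-1}\|\le N^{3d+10}$ outside a set of measure $CN^{2d+6}N^{-3d-10}$. The union of these sets over $j$ has measure less than $r/2$. Since $\|\partial_\beta\mathcal B\|\le CN^2$, the bound persists, up to a factor $2$, on the stated complex disc.

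*Step 3: decay across the regular sites.* Let $f$ have order $R$, and put $w=\mathcal B^{-1}f$ and $w_p=(1-\Pi_{\varpi-b^2+pb})w$. On the sites of $w_{p+1}$ we have $\mathcal Dw=-\mathcal Aw_p$. Thus $\|w_{p+1}\|_2\le\frac12\|w_p\|_2$, and
$$\|(\mathcal D+\mathcal A)w-f\|_2=\|(1-\Pi_\varpi)\mathcal Aw_{b-1}\|_2\le\Theta2^{-b}\|w\|_2.$$
We take $G_j=a^{-1}\mathcal B^{-1}$. ∎

## 5. The persistence theorem

### 5.1 Technical set-up

We keep the notation of Section 4.3.

**Lemma 5.1 (correction).** *There is $C_*$ with the following property. Suppose that $(U,c)$ has a system of inverses on a disc, and that its defect there is at most $\epsilon$, where $2^{-b/2}\le\epsilon\le N^{-C_*}$. Then on that disc there is a family of order $N$, within $N^C\epsilon$ of $(U,c)$, whose defect is at most $\epsilon^{16}$.*

*Proof.* We make thirty steps, always using the inverses of the initial family. Suppose that the current family has order $R_j/5$, has defect at most $\epsilon_j\le\epsilon$, and is within $N^C\epsilon$ of the initial one. Let $F,Y,\mathcal L,\mathcal M$ refer to the current family. Write $\approx$ for equality up to $O(N^C\epsilon\epsilon_j)$.

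By (4.3), the function $a^{-1}\langle F,Y_k\rangle$ has a periodic primitive $p_k$ of mean zero. The function $F+p\cdot Y$ has order $R_j$, and we set
$$w=-G_j(F+p\cdot Y).$$
The current and initial operators $\mathcal M$ differ by $O(N^C\epsilon)$ on functions of order $N$, because the term $\beta Q$ cancels. Thus, with $\psi=\langle w,Y\rangle$ and $\zeta=\langle w,iY\rangle+p$,
$$\mathcal Lw+F+\psi\cdot iY+\zeta\cdot Y\approx0.\tag{5.1}$$

Pair (5.1) with $Y_k$. By (4.1)–(4.3), $a\zeta'+\Gamma\zeta\approx0$. The matrix $\Gamma/a$ is close to a real, uniformly positive matrix. Dividing by $a$, multiplying by $\bar\zeta$ and taking the real part of the integral over a period, we get $\zeta\approx0$.

Let $-\delta c$ be the mean of $\psi$. Let $\phi$ be the periodic solution, of mean zero, of $-a\phi'=\psi+\delta c$. Put $v=w+\phi\cdot Y$. Then $v$ and $\delta c$ are $O(N^C\epsilon_j)$, and by (4.1) and (5.1),
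$$F(U+v,c+\delta c)\approx F+\mathcal Lv-\delta c\cdot iY\approx F+\mathcal Lw+\psi\cdot iY\approx0.$$
The term $\beta QU$ is linear and does not involve $c$, so these errors contain no factor $\beta$.

The new family has order $3R_j=R_{j+1}/5$. For $C_*$ large, its defect is at most $\epsilon^{1/2}\epsilon_j$. Thirty steps give the result. ∎

Let $I_0=[-3L_0,3L_0]$. We say that two families *agree up to $e$* on a disc if, throughout that disc,
$$|c-\tilde c|+\sup_{\tau\in I_0}\|U(\tau)-\tilde U(\tau)\|_{H^s}\le e.$$

**Lemma 5.2 (pigeonhole).** *Consider families of order $N$ on a disc of radius $2r$, all bounded by a fixed constant. For large $N$, they can be divided into at most $\exp(N^{d+4})$ classes, within each of which they agree up to $e^{-N/2}$ on the concentric disc of radius $r$.*

*Proof.* Expand in $(\beta-\beta')/r$ up to degree $N$, where $\beta'$ is the centre. The error is $O(2^{-N})$. Bernstein's inequality $\|\partial_\tau^pU\|\le N^p\|U\|$ shows that expanding each coefficient in $\tau$, up to degree $CN$, gives an error $O(e^{-N})$ on $I_0$.

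In an orthonormal basis of $H^s$, this leaves $O(N^{d+2})$ scalar coefficients, bounded by $e^{CN\log N}$. It suffices to prescribe each of them up to $e^{-CN}$. The logarithm of the number of choices is $O(N^{d+3}\log N)$. ∎

Fix a real even function $\varrho$ whose Fourier transform is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Taking the transform in a Gevrey class, we arrange that every derivative of $\varrho$ is $O(e^{-2\sqrt{|\tau|}})$. Put $\varrho_R(\tau)=R\varrho(R\tau)$.

**Lemma 5.3 (concatenation).** *Let $(U_j,c_j)$, $1\le j\le L$, be admissible $T$-periodic families of order $N'$. Suppose that they have defect at most $e$ and agree up to $e$, where $e\ge e^{-\sqrt{N'}}$. Then there is an $LT$-periodic $\tilde U$ of order $2N'$ such that $(\tilde U,c_1)$ has defect at most $Ne$, and*
$$\|\partial_\tau^p(\tilde U-U_j)(\tau)\|_{H^s}\le C_pN^pe\qquad\text{for }(j-1)T-L_0\le\tau\le jT+L_0.\tag{5.2}$$

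*Proof.* On $\mathbb R/LT\mathbb Z$, let $\chi_j=\mathbf 1_{[(j-1)T,jT)}*\varrho_{N'}$. Then $\sum\chi_j=1$. Define $\tilde U=\sum\chi_jU_j$, which has order $2N'$.

Let $\tau$ be within $3L_0$ of the $j$-th block. If $\tau\in I_0+T\mathbb Z$, all the $U_l(\tau)$ agree up to $e$. Otherwise, only the tails of $\varrho_{N'}$ contribute to the $\chi_l$ with $l\ne j$. In both cases,
$$\sum_l\big(|\chi_l|+|\chi_l'|/N'\big)\|U_l(\tau)-U_j(\tau)\|_{H^s}\le Ce.\tag{5.3}$$
This gives (5.2) for $p=0$, on a larger interval. The general case follows by differentiating $\tilde U-U_j=(\tilde U-U_j)*\varrho_{4N'}$.

Finally, since $\nabla M_\beta$ is affine,
$$F(\tilde U,c_1)=\sum_l\chi_lF(U_l,c_1)-ia_1\sum_l\chi_l'(U_l-U_j)+\nabla\mathcal N_\beta(\tilde U)-\sum_l\chi_l\nabla\mathcal N_\beta(U_l).$$
By (5.3), this is $O(N'e)$. ∎

### 5.2 The iterative algorithm

For a small $\alpha>0$, set
$$N_k=\beta_0^{\alpha6^k}\quad(k\ge-1),\qquad e_k=\beta_0^{-3\cdot12^k},\qquad r_k=N_k^{-6d-18}.$$
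We first choose $\alpha$ so small that each of the finitely many factors $N_{k+1}^C$ in the iteration is at most $e_k^{-1/100}$. We then take $\beta_0$ large. In particular, $e^{-\sqrt{N_k}}\le e_k$ for all $k\geq0$.

**Proposition 5.4.** *For each $k\ge0$ there are a disc $D_k$ of radius $r_k$ with real centre, a period $T_k\in[N_k^{d+5},CN_k^{d+5}]$, a finite set $\mathcal W_k$, and $T_k$-periodic families $(U_w,c_w)$, $w\in\mathcal W_k$, on $D_k$, with the following properties.*

*(i) The families have order $N_k$, have defect at most $e_k$, and agree up to $e_k$. They are $\eta_k$-admissible, with $\sup_k\eta_k\to0$ as $\beta_0\to\infty$.*

*(ii) $T_k^{-1}\log\#\mathcal W_k\ge h_0-2\sum_{j=0}^kN_j^{-1}$.*

*(iii) The disc $D_0$ is centred at $\beta_0$. The set $\mathcal W_0$ consists of curves $V$ from (H2), and $\|U_V-V\|\le\beta_0^{-1/3}$.*

*(iv) We have $\overline{D_{k+1}}\subset D_k$, $T_{k+1}=LT_k$ and $\mathcal W_{k+1}\subset\mathcal W_k^L$, for an integer $L$ depending on $k$. For $w=(w_1,\dots,w_L)\in\mathcal W_{k+1}$ and all $p,p'\ge0$,*
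$$|c_w-c_{w_j}|+\|\partial_\tau^p(U_w-U_{w_j})(\tau)\|_{H^{s+p'}}\le C_{p,p'}N_{k+1}^{C+p+p'}e_k$$
*whenever $\tau$ is within $L_0$ of the $j$-th block.*

*Proof.* *The first step.* Take $T_0$ and the curves $V$ from (H2), with their constants $c=(a,\lambda)$. All derivatives of these curves are uniformly bounded. Therefore $V^\flat=V*\varrho_{N_{-1}/2}$ differs from $V$ by $O(\beta_0^{-1})$ in $C^2$. Put
$$U=V^\flat-\beta^{-1}Q^{-1}(1-P)\nabla\mathcal N_\infty(V^\flat).$$
On $|\beta-\beta_0|<\beta_0/2$, this family has order $2N_{-1}$ and defect $O(\beta_0^{-1/2})$. It is $O(T_0^{-1})$-admissible.

Lemmas 4.4(i) and 5.1, with $N=N_0$, reduce the defect below $e_0$ by a correction of size $N_0^C\beta_0^{-1/2}$. Bernstein's inequality and Cauchy's estimate on this large disc show that the corrected family is $o(1)$-admissible on $D_0$. Let $\mathcal W_0$ be a largest class given by Lemma 5.2.

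*The inductive step.* Put $N'=N_k$, $N=N_{k+1}$ and $L=\lceil N^{d+5}/T_k\rceil$. For each word in $\mathcal W_k^L$, Lemma 5.3 gives a family on $D_k$ with defect at most $Ne_k$. By (5.2) and Cauchy's estimate, it is $(\eta_k+e_k^{1/2})$-admissible on the concentric disc of radius $r_k/2=\frac12N^{-d-3}$. Here we used $\beta_0\le e_k^{-1/3}$.

By Lemma 4.4(ii), each word has a system of inverses near at least half, in measure, of the real points within $r_k/4$ of the centre. By Fubini's theorem, one such point works for at least half of the words. We take it as the centre of $D_{k+1}$.

For these words, apply Lemma 5.1 on the disc of radius $2r_{k+1}$, with $\epsilon=Ne_k$. The new defect is at most $(Ne_k)^{16}\le e_k^{12}=e_{k+1}$. The bound on the correction, together with (5.2) and Bernstein's inequality, gives (iv). Cauchy's estimate then gives admissibility on $D_{k+1}$, with $\eta_{k+1}=\eta_k+2e_k^{1/2}$.

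Let $\mathcal W_{k+1}$ be a largest class given by Lemma 5.2. Then (i) holds, and
$$\log\#\mathcal W_{k+1}\ge L\log\#\mathcal W_k-\log2-N^{d+4}.$$
Dividing by $T_{k+1}\ge N^{d+5}$ proves (ii). ∎

### 5.3 Proof of Proposition 2.4

Let $\beta$ be the common point of the discs $D_k$. It is real, and we evaluate all families there. By (i) and (iv), the constants $c_w$ converge as $k\to\infty$ to a single limit $(a,\lambda)$, with $a=1+o(1)$ as $\beta_0\to\infty$.

For every $p$, the series $\sum_kN_{k+1}^pe_k$ converges. Hence each space-time derivative of $U_w$ is bounded, uniformly in $k$ and $w$.

Put $h_1=h_0-2\sum_{j\ge0}N_j^{-1}$. For $m>k$, let $\mathcal W_{k,m}$ be the set of words of level $k$ that occur as blocks in words of level $m$. These finite sets decrease with $m$, and
$$e^{h_1T_m}\le\#\mathcal W_m\le(\#\mathcal W_{k,m})^{T_m/T_k}.$$
Their intersection $\mathcal W_{k,\infty}$ therefore has at least $e^{h_1T_k}$ elements.

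Take $w\in\mathcal W_{k,\infty}$. For each $m>k$, choose a word of level $m$ containing $w$, and translate its function so that the block $w$ occupies $[0,T_k]$. By the Arzelà–Ascoli theorem, a subsequence converges locally in $C^\infty$ to a function $U^w$. Since $e_m\to0$, we have $F(U^w,(a,\lambda))=0$ on $\mathbb R$. Thus $U^w(a\tau)$ is a global solution of the Hamiltonian $H_\beta+\lambda M_\beta$.

Let $\mathcal K_0$ be the closure of the union of all these orbits, over all $k$ and $w$. It is bounded in every Sobolev space, so it is compact in $C^\infty$. Solutions bounded in $H^s$ are unique and depend continuously on their data, by Gronwall's inequality in $\mathfrak h$. Hence $\mathcal K_0$ is invariant. By (iii) and (iv), it lies within $o(1)$ of $K$ in $H^s$.

Each $w\in\mathcal W_{k,\infty}$ is a string of curves from $\mathcal W_0$. On the successive intervals of length $T_0$ in $[0,T_k]$, the function $U^w$ is within $o(1)$ of these curves. By (H2), distinct words give solutions that are $\delta_0/2$-separated on $[0,T_k/a]$. Letting $k\to\infty$, we obtain
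$$h_{\rm top}(\mathcal K_0)\ge ah_1=h_0-o(1).$$
This proves the proposition. ∎
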